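# Fröberg's conjecture holds in every fixed degree in sufficiently many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $D$ we prove Fröberg's conjecture through degree $D$, for any number of generic forms of any degrees at least two, once the number of variables $n$ is large in terms of $D$. The characteristic is zero or greater than $D$. Consequently, for fixed $d$ and $\varepsilon>0$ and large $n$, the full conjecture holds whenever at least $\varepsilon n^d$ of the forms have degree $d$.

## 1. Introduction

Let $f_1,\dots,f_r$ be generic forms of degrees $d_i\ge2$ in $S=k[x_1,\dots,x_n]$, and let $R=S/(f_1,\dots,f_r)$. Fröberg [F] conjectured in 1985 that the Hilbert series of $R$ is

$$H_R(t)=\left[\frac{\prod_i(1-t^{d_i})}{(1-t)^n}\right],\tag{1}$$

where the brackets truncate a series before its first nonpositive coefficient.

Diethorn et al. [D1, D2] study the resolutions of $n+1$ quadrics, with the aim of understanding general quadrics. Their work rests on the known case $r=n+1$ of (1). For more generators, even the Hilbert function is unknown in general.

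**Previous results.** The conjecture holds for $r\le n$, for $n=2$ [F], for $n=3$ [An], and in characteristic zero for $r=n+1$ [S, W]. Finitely many further cases have been checked by computer, for example in [FH].

For forms of one degree $d$, Hochster and Laksov [HL] proved it in degree $d+1$. Criteria for further degrees appear in [Au, MM, N], and for mixed degrees in [BC]. The strongest general results I know are those of Boij, Dannetun and Lundqvist [BDL]. Over any infinite field, they prove the conjecture through degree $d+2$ when $d>2$, and through degree $2d-1$ when $n$ is large.

The latter result stops just before the first Koszul relations appear. It gives the full conjecture for $r\gtrsim \dim S_d/\binom{2d-1}{d}$. For quadrics it reaches degree $3$, and gives the full conjecture for $r\ge (n+1)(n+2)/6$.

**New results.** We remove the bound $2d-1$ and allow mixed degrees.

**Theorem A.** *For every $D$ there is $n_0(D)$ with the following property. If $n\ge n_0(D)$ and $\operatorname{char}k$ is zero or greater than $D$, then (1) holds modulo $t^{D+1}$ for every $r$ and all $d_1,\dots,d_r\ge2$.*

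**Theorem B.** *For $d\ge 2$ and $\varepsilon>0$ there is $n_1$ with the following property. Suppose $n\ge n_1$, the characteristic is zero or greater than $n_1$, and at least $\varepsilon n^d$ of the $f_i$ have degree $d$. Then:*

1. *Formula (1) holds in all degrees.*
2. *Multiplication on $R$ by a generic form of any degree has maximal rank in every degree. In particular, $R$ has the weak Lefschetz property.*
3. *If $e$ is the top degree of $R$, then for $j-i\le e-2$ the Betti numbers $\beta^S_{ij}(R)$ are those of the Koszul complex on $f_1,\dots,f_r$.*

Thus, in characteristic zero and for fixed $d$, the conjecture holds for a proportion $1-o(1)$ of the values $1\le r\le\dim S_d$. We do not compute $n_0(D)$. The theorems do not settle the whole conjecture: for example, they do not reach the top degrees for $n+2$ quadrics.

**Method.** Sections 3–6 show that failure in degree $D$ is possible only when the predicted dimension is very close to zero. This is proved for polynomial rings and for small modifications of them, using an expansion inequality and a discrete maximum principle. Section 7 constructs a degeneration of the polynomial ring in which a positive proportion of the degree $D$ part can be put in general position. Section 8 uses this freedom to remove the remaining error.

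The last step follows the idea of absorption in combinatorics, as in [K]. The degeneration encodes a computation by rewriting rules, in the spirit of [MaM]. Proposition 3 was suggested by the tightness of Shearer's bound for generic quantum satisfiability [HLSZ]. No results of these three papers are used.

## 2. Regularity in bounded degree

Fix $D\ge2$, and assume the characteristic is zero or greater than $D$. Constants may depend on $D$, but not on the field. We take $k$ algebraically closed and extend it freely. A form is *generic* if its coefficients are algebraically independent over a field of definition of all previous data. Generic forms minimize the Hilbert function of the quotient in each degree.

Let $B$ be a finitely generated graded commutative algebra with $B_0=k$. It is *standard* if it is generated by $B_1$. For forms $f_i$ of positive degrees $d_i$, let $K_i$ be the kernel of $f_i$ on $B/(f_1,\dots,f_{i-1})$. Call the sequence *$j$-regular* if each $K_i$ vanishes in degrees at most $j-d_i$; compare [Di].

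Write $h_j$ and $\chi_j$ for the coefficients of $H_{B/(f)}$ and $H_B\prod(1-t^{d_i})$. The identity

$$H_{B/(f)}-H_B\prod_i(1-t^{d_i})=\sum_i t^{d_i}H_{K_i}\prod_{l>i}(1-t^{d_l})$$

gives the following facts.

* The sequence is $j$-regular if and only if $h_i=\chi_i$ for all $i\le j$. If it is $(j-1)$-regular, then $h_j\ge\chi_j$.
* Hence $j$-regularity is independent of order and passes to subsequences.
* If some sequence is $j$-regular, so is the generic sequence of the same degrees. This follows by semicontinuity and induction on $j$.
* Two $j$-regular sequences on $B$ and $B'$ together form a $j$-regular sequence on $B\otimes B'$.

Let $N=\dim B_1$, $0\le n\le N$, and $\mathbf r=(r_2,\dots,r_D)$. Define $B(n,\mathbf r)$ to be the quotient of $B$ by $N-n$ generic linear forms and $r_d$ generic forms of each degree $d$. Write $h_j(n,\mathbf r)$ and $\chi_j(n,\mathbf r)$ for the numbers attached to this sequence, and call $(n,\mathbf r)$ $j$-regular if the sequence is. Let $\mathbf e_d$ be the list consisting of one form of degree $d$. For a polynomial ring $B$, these notions do not depend on $N\ge n$.

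Put
$$h=h_D,\qquad \chi=\chi_D,\qquad z=h-\chi .$$
Call $(n,\mathbf r)$ *defective* if it is not $D$-regular and $h\neq0$. Our main task is the following statement.

**Theorem C.** *For the polynomial ring, no pair $(n,\mathbf r)$ is defective once $n$ is large in terms of $D$.*

We use standard facts about reverse lexicographic generic initial ideals [E, Proposition 15.12 and §15.9]. They preserve inclusions and the Hilbert functions of generic linear sections. For the initial ideal, these sections are computed by setting the last variables to zero. In degrees at most $D$ the initial ideal is *strongly stable*: if it contains a monomial $ux_l$, it contains $ux_i$ for $i<l$.

Suppose $B(N,\mathbf r)$ is standard, and suppress $\mathbf r$. For $1\le j\le D$,

$$h_j(n)\le n^j,\qquad 0\le h_j(n)-h_j(n-1)\le h_{j-1}(n).\tag{2}$$

The last inequality is an equality if $(n-1,\mathbf r)$ is $j$-regular. Also, for $n>\nu$,

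$$h_j(\nu+1)\ne0\quad\Longrightarrow\quad h_j(n)\ge (n-\nu)^j/j!.\tag{3}$$

Indeed, strong stability keeps every monomial of degree $j$ in $x_{\nu+1},\dots,x_n$ outside the generic initial ideal. The hypothesis of (3) holds if $(\nu,\mathbf r)$ is $j$-regular.

A *$j$-window* for $(B,\mathbf r)$ is an interval $[a,b]\subseteq[0,N]$ with integer endpoints such that $h_j(a,\mathbf r)=0$ and $(b,\mathbf r)$ is $j$-regular. A window for an algebra means the case $\mathbf r=0$. A window $[a,b]$ for $(B,\mathbf r)$ is also a window for the algebra $B(n,\mathbf r)$ when $n\ge b$.

If $[a,b]$ is a $D$-window and $(n,\mathbf r)$ is defective, then $a<n<b$. If this pair is also $(D-1)$-regular, then

$$h,z\ge1,\qquad |\chi|\le h+z\le (b-a)b^{D-1}.\tag{4}$$

To see this, sum (2) from $a$ to $n$, and sum $z(\nu-1)-z(\nu)\le h_{D-1}(\nu)$ over $n<\nu\le b$.

## 3. Expansion of ideals

For a homogeneous ideal $T$ of a standard algebra $R$ with $R_i\ne0$, put
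$$\omega_i(T)=\frac{\dim T_i}{\dim (R/T)_i}\in[0,\infty].$$
Call $R$ *$c$-expanding through degree $j$* if $R_j\neq 0$ and $\omega_i(T)\ge(1+c)\,\omega_{i-1}(T)$ for all $T$ and all $1\le i\le j$.

**Lemma 1.** *Given $1\le j\le D$ and $0<\gamma<1$, there are $c,\delta>0$ such that the following holds for large $n$. Let $R$ be standard with $\dim R_1=n$. Suppose that for each $1\le i\le j$ it has an $i$-window of length at most $\delta n$ inside $[0,(1-\gamma)n]$. Then $R$ is $c$-expanding through degree $j$.*

*Proof.* The case $j=1$ is immediate, since $T_0=0$ or $T=R$. By induction it suffices to compare $\omega_j$ with $\omega_{j-1}$. We may assume $0<\omega_{j-1}<\infty$.

Write $R=S/I$ and $R/T=S/J$, and replace $I\subseteq J$ by their generic initial ideals. Let $R^\nu$ and $T^\nu$ be obtained by setting $x_{\nu+1}=\dots=x_n=0$. Put
$$\tau(\nu)=\dim T^\nu_{j-1},\qquad \alpha(\nu)=\dim(R^\nu/T^\nu)_{j-1},\qquad \sigma=\tau+\alpha,\qquad\omega=\tau/\alpha.$$
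The functions $\tau$ and $\alpha$ count monomials, so they are nondecreasing.

Let $[a,b]$ be the $j$-window. The lower windows may be shortened to end at or before $b$, because the linear sequence at $b$ is $j$-regular and $R^{b+1}_j\ne0$.

*Step 1: a restriction inequality.* Let $0<\epsilon\le\gamma/2$. We claim there is $c_\epsilon>0$ such that, for $\delta$ small and $n$ large in terms of $\epsilon$,

$$\omega(\nu-1)\ge(1+c_\epsilon/n)\,\omega(\nu)\qquad(b+\epsilon n\le\nu\le n).\tag{5}$$

This is an analogue of Green's hyperplane restriction theorem [G].

By induction, with $\epsilon$ in place of $\gamma$, the algebra $R^\nu$ is $c'$-expanding through degree $j-1$, where $c'$ depends only on $j$ and $\epsilon$. We may assume $0<\omega(\nu)<\infty$. Let
$$W=\{g\in R^\nu_{j-2}:x_\nu g\in T^\nu\}.$$
Strong stability gives $R^\nu_1W\subseteq T^\nu_{j-1}$. Since $x_\nu$ is injective on $R^\nu_{j-2}$,
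$$\tau(\nu)-\tau(\nu-1)=\dim W,\qquad \alpha(\nu)-\alpha(\nu-1)=\dim R^\nu_{j-2}/W.$$

Put $u=1-\alpha(\nu-1)/\alpha(\nu)$ and $v=1-\tau(\nu-1)/\tau(\nu)$. Expansion, applied to the ideal generated by $W$ and $T^\nu_{j-1}$, gives $u\ge(1+c')v$. A weighted average of $u$ and $v$ equals $\dim R^\nu_{j-2}/\dim R^\nu_{j-1}\ge1/n$, so $u\ge1/n$. Therefore
$$\frac{\omega(\nu-1)}{\omega(\nu)}=\frac{1-v}{1-u}\ge1+u-v\ge1+\frac{c'}{(1+c')n}.$$
This proves (5).

*Step 2: summation.* Let $\mathcal N$ be the set of integers in $[b+\epsilon n,n]$. Let $\mathcal L\subseteq\mathcal N$ consist of those in $[(1-\gamma/2)n,(1-\gamma/4)n]$.

By (5), $\omega(\nu)\ge\omega(n)$ on $\mathcal N$. By (5) with $\gamma/2$ in place of $\epsilon$, we have $\omega(\nu)\ge(1+c_1)\omega(n)$ on $\mathcal L$, with $c_1>0$ independent of $\epsilon$. On $\mathcal L$ we also have, by (3),
$$\frac{\tau(\nu)}{\tau(n)}\ge\frac{\sigma(\nu)}{\sigma(n)}\ge\frac{(\gamma/2)^{j-1}}{(j-1)!}.$$
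So $\mathcal L$ carries a fixed positive fraction of $\sum_{\mathcal N}\tau$. Since $\tau-\omega(n)\alpha$ is nonnegative on $\mathcal N$ and at least $\frac{c_1}{1+c_1}\tau$ on $\mathcal L$, we get

$$\sum_{\mathcal N}\tau\ge(1+c_2)\,\omega(n)\sum_{\mathcal N}\alpha,\tag{6}$$

with $c_2>0$ independent of $\epsilon$.

Now sort the monomials of degree $j$ by their last variable. Multiplication by $x_\nu$ is injective on $R^\nu_{j-1}$ for $\nu>b$, and $R^a_j=0$. Hence
$$\dim T_j\ge\sum_{\mathcal N}\tau,\qquad 
\dim(R/T)_j\le\sum_{a<\nu\le n}\alpha(\nu)\le\Bigl(1+\frac{2(\epsilon+\delta)}{\gamma}\Bigr)\sum_{\mathcal N}\alpha .$$
The last step uses the monotonicity of $\alpha$. Choose $\epsilon$, and then $\delta$, sufficiently small, and apply (6). ∎

## 4. Comparing a linear form with a form of higher degree

**Lemma 2.** *Suppose $(n-1,\mathbf r)$ is $(D-1)$-regular on $B$, and $R=B(n,\mathbf r)$ is standard and $c$-expanding through degree $D-1$. Let $r_d\ge1$, and let $h,z$ be the values at $(n,\mathbf r)$. Then*
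$$(h,z)(n-1,\mathbf r)=(h-p,\;z+\bar p),\qquad (h,z)(n,\mathbf r-\mathbf e_d)=(h+q,\;z-\bar q)$$
*for nonnegative integers $p,\bar p,q,\bar q$ satisfying*
$$P:=p+\bar p=\dim R_{D-1},\qquad Q:=q+\bar q=\sum_{i\ge1}\dim R_{D-id},$$
$$\bar p\,q\ge(1+c)\,p\,\bar q.\tag{7}$$

In particular, $0<P\le n^{D-1}$ and $0<Q\le2n^{D-d}$ for $n\ge2$.

*Proof.* Let $p,\bar p$ be the rank and nullity of a generic linear form $R_{D-1}\to R_D$. Write $R=R'/(f)$, where $R'=B(n,\mathbf r-\mathbf e_d)$ and $f$ is generic of degree $d$. Let $q,\bar q$ be the rank and nullity of $f:R'_{D-d}\to R'_D$. All assertions except (7) follow from $(D-1)$-regularity.

Define an ideal $T\subseteq R$ by
$$T_j=\{g\in R_j:gR_{D-j}=0\}\quad(j<D),\qquad T_j=R_j\quad(j\ge D).$$
Every linear form kills $T_{D-1}$, so $\bar p/p\ge\omega_{D-1}(T)$.

Suppose $g\in R'_{D-id}$ and $f^ig=0$. We claim that the image of $g$ in $R$ lies in $T$. Let $\ell\in B_1$ be defined over $k$. Differentiating with respect to the coefficients of $f$ gives a derivation $\partial$ of $R'$, over the extended field, with $\partial f=\ell^d$. Applying $\partial^i$ to $f^ig=0$ gives
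$$i!\,\ell^{id}g\equiv0\pmod f.$$
By the assumption on the characteristic, $i!\ne0$ and the powers $\ell^{id}$ span $R_{id}$. The claim follows.

Filter the kernel of $f$ on $R'_{D-d}$ by its intersections with $f^{i-1}R'_{D-id}$, for $i\ge1$. By the claim, its $i$th graded piece lies in the image of
$$T_{D-id}\longrightarrow f^{i-1}R'_{D-id}\big/f^iR'_{D-(i+1)d}.$$
Thus $\bar q\le\sum_i\dim T_{D-id}$, and so $q\ge\sum_i\dim(R/T)_{D-id}$. Since $d\ge2$, expansion gives
$$(1+c)\,\bar q/q\le(1+c)\max_i\omega_{D-id}(T)\le\omega_{D-1}(T)\le\bar p/p .$$
This is (7). ∎

## 5. Windows for the polynomial ring

In this section $B$ is a polynomial ring. Let $a_j(\mathbf r)$ be the largest $n$ with $h_j(n,\mathbf r)=0$. Let $b_j(\mathbf r)$ be the least $n$ for which $(n,\mathbf r)$ is $j$-regular.

Then $a_j\le b_j\le\sum r_d$ and $a_1=b_1=0$. Both numbers are nondecreasing in $j$ and in $\mathbf r$, and depend only on $r_2,\dots,r_j$. Moreover,

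$$r_d\le b_D^d,\qquad \frac{a_D^D}{D!}\le\sum_d r_da_D^{D-d},\qquad b_j(\mathbf r+\mathbf r')\le b_j(\mathbf r)+b_j(\mathbf r').\tag{8}$$

The first two inequalities are dimension counts. The third follows by using disjoint sets of variables.

**Proposition 3.** *For $j\le D$, we have $b_j-a_j=o(b_j)$ as $b_j\to\infty$, uniformly in $\mathbf r$.*

*Proof.* By induction on $D$, assume this for $j<D$.

*Claim.* Fix $0<\epsilon<1$. If $N$ is large, $(N,\mathbf r)$ is $(D-1)$-regular, and $\chi(N,\mathbf r)\ge\epsilon N^D$, then $z(N,\mathbf r)=0$.

Suppose not. Set $s=N^{D-1/2}$ and $\Pi=ze^{\chi/s}$. Call a pair $(n,\mathbf r')$ with $n\le N$ and $\mathbf r'\le\mathbf r$ *admissible* if it is $(D-1)$-regular, $z>0$, and $\chi\ge\epsilon N^D/2$. Starting at $(N,\mathbf r)$, we construct an infinite strictly decreasing sequence of admissible pairs, which is absurd.

At an admissible pair, (2) gives $n-a_D(\mathbf r')\ge\epsilon N/2$. For $j<D$, induction gives
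$$b_j(\mathbf r')\le a_j(\mathbf r')+o(N)\le n-\epsilon N/3.$$
Some $r'_d$ is positive, since $z>0$. So Lemmas 1 and 2 apply, and (7) gives $\bar p/P\ge\bar q/Q$. Make the following step.

* If $\bar q/Q\le z/s$, remove a form of degree $d$. This multiplies $\Pi$ by at least $(1-Q/s)e^{Q/s}\ge1-Q^2/s^2$.
* Otherwise, lower $n$ by one. This multiplies $\Pi$ by at least $(1+P/s)e^{-P/s}\ge1-P^2/s^2$.

Since $h(N,\mathbf r)>0$, we have $r_d\le N^d$ for each $d$. The losses $P^2/s^2$ and $Q^2/s^2$ over all steps therefore sum to at most
$$N\cdot N^{-1}+\sum_{d=2}^DN^d\cdot4N^{1-2d}\le2.$$
Thus $\Pi$ stays above $e^{-4}e^{\epsilon N^D/s}$.

The new pair is $(D-1)$-regular and has $z>0$. It has $\chi>0$, since one step changes $\chi$ by at most $N^{D-1}$. Hence $z\le h\le N^D$, and the bound on $\Pi$ gives
$$\chi\ge\epsilon N^D-s(4+D\log N)\ge\epsilon N^D/2.$$
So the new pair is admissible. This proves the claim.

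If $b_D=b_{D-1}$, then $b_D-a_D\le b_{D-1}-a_{D-1}$ and induction applies. Otherwise apply the claim with $N=b_D-1$. Together with (3), it gives
$$(b_D-a_D)^D/D!\le h(b_D)=\chi(b_D)\le\epsilon b_D^D+b_D^{D-1}.$$
As $\epsilon$ is arbitrary, the proposition follows. ∎

**Lemma 4.** *There is $0<\gamma_0<1$ such that $b_{D-1}\le(1-\gamma_0)b_D$ whenever $b_D$ is large.*

*Proof.* Otherwise there is a sequence of examples with $n=b_D\to\infty$ and $b_{D-1}/n\to1$. Proposition 3 and (2) give $h_{D-1}(n)=o(n^{D-1})$.

By (8), we may pass to a subsequence on which $r_d/n^d\to\rho_d\ge0$. For $j\le D$ the numbers $h_j(n)/n^j=\chi_j(n)/n^j$ then converge to limits $\pi_j\ge0$ with
$$\sum\pi_jt^j\equiv\exp\Bigl(t-\sum_d\rho_dt^d\Bigr)\pmod {t^{D+1}}.$$
Let $j\le D-1$ be least with $\pi_j=0$. Differentiation gives
$$0\le(j+1)\pi_{j+1}=-\sum_{d=2}^{j+1}d\rho_d\,\pi_{j+1-d}.$$
Hence $\rho_2=\dots=\rho_{j+1}=0$. But then $\pi_j=1/j!$, a contradiction. ∎

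## 6. Narrow windows become much narrower

The next result applies to any graded algebra $B$. It uses the strict gain $1+c$ in (7).

**Proposition 5.** *Given $2\le d\le D$ and $0<\gamma<1$, there are $\delta,C>0$ such that the following holds for large $N$. Let $\dim B_1=N$ and $r_d\ge\gamma N^d$. Suppose that for each $\mathbf r'=\mathbf r-i\mathbf e_d$ with $0\le i\le\gamma N^d$:*

1. *$B(N,\mathbf r')$ is standard;*
2. *$(B,\mathbf r')$ has $j$-windows $[a'_j,b'_j]$ of length at most $\delta N$ for $1\le j\le D$, with $b'_j\le a'_D-\gamma N$ for $j<D$.*

*Then every defective pair $(n,\mathbf r)$ satisfies $|\chi(n,\mathbf r)|\le CN^{D-1}\log N$.*

*Proof.* A defective pair $(n,\mathbf r')$ has $n>a'_D$. So, for small $\delta$, Lemmas 1 and 2 apply to it when $r'_d\geq 1$, with $c$ depending only on $D$ and $\gamma$. By (3) and (4),

$$h,z\ge1,\qquad h+z\le\delta N^D,\qquad Q\ge(\gamma N)^{D-d}/D!.\tag{9}$$

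Put
$$\kappa=\sqrt{1+c},\qquad c_1=\tfrac12(1-\kappa^{-1}),\qquad s=2N^{D-1}/c_1.$$
Define
$$\phi(x)=xe^{x/s},\qquad\theta(x)=\frac1x+\frac1s,\qquad\Pi=\phi(h)\phi(z).$$
Convexity gives $\phi(x+y)\ge\phi(x)(1+\theta(x)y)$ for $x>0$ and $x+y\ge0$.

Suppose $\Pi>\phi(s)^2$ at a defective pair. Then $\max(h,z)>s$, so $\min(\theta(h),\theta(z))\le2/s$. By (7), at least one of the following holds.

* $\theta(z)\bar p\ge\kappa\,\theta(h)p$. In this case lower $n$, and put $u=\theta(z)\bar p$, $v=\theta(h)p$.
* $\theta(h)q\ge\kappa\,\theta(z)\bar q$. In this case remove a form of degree $d$, and put $u=\theta(h)q$, $v=\theta(z)\bar q$.

In either case $u\ge\kappa v$, and $v=\min(u,v)\le2N^{D-1}/s=c_1$. The step multiplies $\Pi$ by at least
$$(1+u)(1-v)\ge1+u(1-\kappa^{-1}-c_1)=1+c_1u.$$
So the new pair again has $\Pi>\phi(s)^2$, and in particular is defective.

In the second case $u\ge(u+v)/2\ge Q/2s$. By (9), that step multiplies $\Pi$ by at least $1+c_2N^{1-d}$, where $c_2>0$ is independent of $\delta$.

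There are at most $N$ steps of the first kind. Starting from $(n,\mathbf r)$, we may therefore continue until $\lfloor\gamma N^d\rfloor$ forms have been removed. At that point $\log\Pi\ge c_2\gamma N/3$. But (9) gives
$$\log\Pi\le2D\log N+c_1\delta N/2,$$
a contradiction for small $\delta$ and large $N$.

Thus $\Pi\le\phi(s)^2$ at every defective $(n,\mathbf r)$. Since $h,z\ge1$, we obtain $|\chi|\le h+z\le2s(1+\log s)$. ∎

## 7. The absorbing degeneration

**Proposition 6.** *Let $2\le d\le D$. There is a constant $L$ such that, for each positive integer $m$ that is nonzero in $k$, there exist:*

* *a polynomial ring $A=k[x,w]$ with at most $Lm$ variables $x$ of degree $1$ and at most $Lm^d$ variables $w$ of degree $d$;*
* *a monomial ideal $M\subset A$;*
* *a space $E\subset A_D$ spanned by $2m^D$ monomials outside $M$,*

*with the following property. For every subspace $Z\subseteq E$, over any extension field, there is a subspace $\Gamma\subseteq E$ of dimension $m^D$ such that:*

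1. *$\dim(Z+\Gamma)=\min(\dim Z+m^D,\,2m^D)$;*
2. *in degrees at most $D$, the ideal $M+(\Gamma)$ is a weight initial ideal of an ideal $(w_i-g_i(x))_i$, with one form $g_i$ of degree $d$ for each variable $w_i$.*

*Proof.* Let $V=k^m$ and $X=V^{\otimes D}$. Call the tensor factors *positions* $1,\dots,D$. A *gate* is an invertible operator acting on a specified set of $d$ positions that includes position $1$, extended by the identity on the other positions. Any invertible operator on at most two positions is a product of at most three gates, by swapping one position with position $1$.

**Step 1: a product of boundedly many gates with all minors nonzero.**

Let $\mu=m^D$. Choose a primitive $\mu$th root of unity $\zeta$, and choose $\beta\ne0$ with $\beta^\mu\ne1$. Index the tensor basis of $X$ by $i=\sum_{a=1}^D i_am^{a-1}$, where $0\le i_a<m$.

The Fourier matrix $\Phi=(\zeta^{il})$ is a product of $O(D^2)$ gates, by the Cooley–Tukey factorization [CT]. Explicitly, for $l=\sum_b l_bm^{D-b}$,
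$$\zeta^{il}=\prod_{a\le b}\zeta^{\,i_al_bm^{D-1+a-b}}.$$
For $b=D,\dots,1$ in turn, apply the Fourier matrix of order $m$ at position $b$, replacing $i_b$ by $l_b$. Then apply the displayed diagonal factors on positions $(a,b)$ for all $a<b$. After the last value of $b$, reverse the order of the positions.

The matrix $\Delta=\operatorname{diag}(\beta^i)$ is a tensor product of operators on single positions. So $G=\Phi\Delta\Phi$ is a product of $O(D^2)$ gates. Its entries are
$$G_{ij}=\sum_{l=0}^{\mu-1}(\beta\zeta^{i+j})^l=\frac{(\beta^\mu-1)\zeta^{-j}}{\beta\zeta^i-\zeta^{-j}}.$$
This is a Cauchy matrix with rescaled columns. By Cauchy's determinant formula, all its minors are nonzero.

**Step 2: the ideal.**

Write $G=G_\ell\cdots G_1$, where gate $G_s$ has position set $J_s\ni1$. A *round* is a list of $D-1$ identity gates whose position sets cover all positions. Pad the product so that it begins with $2D+1$ rounds and ends with another $2D+1$ rounds. The length $\ell$ is bounded in terms of $D$.

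Regard gate $s$ as lying between times $s-1$ and $s$. For each position $p$, the gates involving $p$ cut the times $0,\dots,\ell$ into intervals. For each position and each of its intervals, introduce a *block*: a copy of $V$ spanned by $m$ new variables of degree one.

Let $V_{p,s}$ be the block of position $p$ at time $s$. Thus $V_{p,s}=V_{p,s-1}$ exactly when $p\notin J_s$. For a set $J$ of positions and $v\in V^{\otimes J}$, let $[v]_s\in\prod_{p\in J}V_{p,s}$ be the corresponding multilinear form.

For each gate $s$, introduce a copy $W_s=\{w_s(v)\}$ of $V^{\otimes J_s}$, spanned by $m^d$ new variables of degree $d$. Let $A$ be the polynomial ring on all these variables. Let $I$ be generated by

$$w_s(v)-[v]_{s-1}+[G_sv]_s\qquad(1\le s\le\ell,\ v\in V^{\otimes J_s}).\tag{10}$$

Call the variables in the blocks $V_{p,0}$ and $V_{p,\ell}$ *outer*, and all others *inner*. Choose integer weights such that:

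* outer variables have weight zero, and inner variables of degree one have positive weight;
* every monomial of degree at most $D$ involving a $w$-variable has negative weight;
* distinct monomials of degree at most $D$ in the inner variables have distinct weights.

Let $I_0$ be the initial ideal formed by taking highest-weight parts. In degrees at most $D$, it is invariant under all rescalings of the inner variables.

The *type* of a monomial is the multiset of blocks and spaces $W_s$ containing its factors. An *$s$-move* on a type replaces one of the submultisets
$$\{W_s\},\qquad\{V_{p,s-1}\}_{p\in J_s},\qquad\{V_{p,s}\}_{p\in J_s}$$
by another. Moves partition the types into equivalence classes $\mathcal O$, and $A$, $I$ and $I_0$ decompose as direct sums over these classes.

Call gate $s$ *active* in $\mathcal O$ if an $s$-move is possible from some type in $\mathcal O$. Only the generators (10) of active gates contribute to $I_{\mathcal O}$.

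**Step 3: the main class.**

Consider the class of $\{V_{p,0}\}_{p=1}^D$. Every gate involves position $1$. So this class consists exactly of the types $\{V_{p,s}\}_{p=1}^D$ for $0\le s\le\ell$, together with one intermediate type containing $W_s$ for each gate. Its component of $I$ has dimension $\ell m^D$.

Telescoping (10) shows that, for $v\in X$, the ideal $I$ contains
$$[G_s\cdots G_1v]_s-[v]_0+(\text{terms involving }w).$$
For $0<s<\ell$, every monomial of $[X]_s$ has positive weight. Choosing $v$ so that the first term is any given monomial, we find $[X]_s\subseteq I_0$. For $s=\ell$, we find that $I_0$ contains
$$\Gamma_0=\{[Gv]_\ell-[v]_0:v\in X\}\subset E:=[X]_0\oplus[X]_\ell.$$
By dimension, the main component of $I_0$ equals $\Gamma_0\oplus\bigoplus_{0<s<\ell}[X]_s$.

**Step 4: every other component of degree at most $D$ is spanned by monomials.**

Let $\mathcal O$ be another class of degree at most $D$. We first find a position $q$ that belongs to no active gate.

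Count $W_s$ as one factor at each position in $J_s$. The number of factors at each position is constant on $\mathcal O$. If some position has none, take it as $q$.

Otherwise each position has exactly one factor. Choose a type in $\mathcal O$ with no $W$-factor, and let $V_{1,s}$ be its factor at position $1$. Since the class is not the main one, its factor at some position $q$ differs from $V_{q,s}$. This mismatch forbids any move involving $q$. A gate not involving $q$ changes neither the factor at $q$ nor the block $V_{q,s}$ belonging to the current time. The mismatch therefore persists, and $q$ belongs to no active gate.

The gates involving $q$ cut time into intervals, and no move carries a factor at position $1$ out of its interval. There are at most $D$ such factors. So all active gates lie within at most $D$ of these intervals. Every round contains a gate involving $q$, so each interval contains gates from at most two initial rounds. Hence one of the $2D+1$ initial rounds is entirely inactive.

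Let $s_0$ be the time at which this round starts, and take diagonal matrices $\lambda_1,\dots,\lambda_D\in GL(V)$. Rescale each block $V_{p,s}$ with $s\le s_0$ by $\lambda_p$, and each $W_s$ with $s\le s_0$ by $\bigotimes_{p\in J_s}\lambda_p$.

This preserves the span of (10) for each gate before the inactive round, since those gates are identities. It fixes (10) for each gate after that round, since the round replaces every block. It therefore preserves $I_{\mathcal O}$ and $(I_0)_{\mathcal O}$.

Composing with a rescaling of inner variables shows that $(I_0)_{\mathcal O}$ is invariant under rescaling the variables at time $0$ alone. The final rounds give the same statement at time $\ell$. Thus $(I_0)_{\mathcal O}$ is invariant under all rescalings of variables, so it is spanned by monomials.

**Step 5: general position.**

Let $M$ be generated by the monomials in $I_0$. Steps 3 and 4 show that $I_0=M\oplus\Gamma_0$ in degrees at most $D$. Also $M\cap E=0$, since $I_0\cap E=\Gamma_0$ contains no monomial.

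Choose a one-parameter group $\lambda(t)$ rescaling the outer variables with distinct weights on the monomials of $E$. As $t\to0$, the space $\lambda(t)^{-1}Z$ tends to a coordinate subspace $Z_0$.

All minors of $G$ are nonzero, so all Plücker coordinates of $\Gamma_0$ are nonzero. Hence $Z_0+\Gamma_0$ has the largest possible dimension. By openness, $\Gamma=\lambda(t)\Gamma_0$ satisfies assertion 1 for general $t$. The ideal $\lambda(t)I$ gives assertion 2. ∎

## 8. Proofs of the theorems

### Proof of Theorem C

Suppose $(n,\mathbf r)$ is defective for the polynomial ring, with $n$ arbitrarily large. In this proof $a_j$, $b_j$ and $\chi=\chi(n,\mathbf r)$ refer to the polynomial ring.

Since $a_D<n<b_D$, Proposition 3 shows that both $a_D$ and $b_D$ equal $(1+o(1))n$. By Lemma 4, the pair is $(D-1)$-regular. So (4) gives

$$\chi=o(n^D),\qquad h(n,\mathbf r)>\max(\chi,0).\tag{11}$$

Put $N=2n$. By (8), there are a constant $0<\rho<1$, depending only on $D$, and a degree $d$ with $r_d\ge2\rho N^d$. Set $\gamma=\gamma_0\rho/2$. For every $\mathbf r'=\mathbf r-i\mathbf e_d$ with $0\le i\le\gamma N^d$, (8) and Lemma 4 give

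$$r'_d\ge\rho N^d,\qquad \rho N\le b_D(\mathbf r')\le\tfrac23N,\qquad b_D(\mathbf r')-b_{D-1}(\mathbf r')\ge2\gamma N.\tag{12}$$

Let $\eta>0$ be a small constant, fixed below. Choose an integer $m\in[\eta N/2,\eta N]$ that is nonzero in $k$. Take $A,M,E$ from Proposition 6, with $n_*\le Lm$ variables $x$ and $r_*\le Lm^d$ variables $w$. Adjoin $N-n_*$ variables $y$ of degree one, and put
$$B^+=(A/M)[y],\qquad B^-=B^+/(E).$$
Through degree $D$, the algebra $A/(M,\Gamma)$ has the Hilbert function of $k[x]$. Therefore

$$H_{B^\pm}\equiv(1-t)^{-N}\pm m^Dt^D\pmod{t^{D+1}}.\tag{13}$$

We check the hypotheses of Proposition 5 for both algebras. For small $\eta$ we have $r'_d\ge r_*$. The generic forms of degree $d$ then eliminate the $w$-variables, so $B^\pm(N,\mathbf r')$ is standard.

Next,
$$\bigl[\,a_j(\mathbf r'-r_*\mathbf e_d),\ \ b_j(\mathbf r')+n_*\,\bigr]\tag{14}$$
is a $j$-window for $(B^\pm,\mathbf r')$. For vanishing at the left endpoint, specialize $r_*$ forms to the $w$-variables, leaving a quotient of $k[x,y]$. For regularity at the right endpoint, specialize the whole sequence to generic forms in $k[y]$.

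By (8) and Proposition 3, $b_D(r_*\mathbf e_d)=O(m)$. Subadditivity in (8) and Proposition 3 now put both endpoints of (14) within $O(\eta N)+o(N)$ of $b_j(\mathbf r')$. The implied constant depends only on $D$. In view of (12), we can fix $\eta$ so small that Proposition 5 applies to $B^+$ and $B^-$ for large $N$.

By (13), their predicted dimensions in degree $D$ at $(n,\mathbf r)$ are $\chi\pm m^D$. By (11), these have absolute value of order $N^D$. Proposition 5 therefore shows that $(n,\mathbf r)$ is defective for neither algebra.

On $B^+$ the pair is $(D-1)$-regular, by (12) and (14). Its predicted dimension is positive, so its degree $D$ part is nonzero, and it must be $D$-regular. On $B^-$ the predicted dimension is negative, so it cannot be $D$-regular. Hence

$$\dim B^+(n,\mathbf r)_D=\chi+m^D,\qquad B^-(n,\mathbf r)_D=0.\tag{15}$$

Let $F$ be the generic sequence defining $B^+(n,\mathbf r)$, including its $N-n$ linear forms. Its image in $B^-$ is generic. By (15), the map $E\to(B^+/(F))_D$ is onto, and its kernel $Z$ has dimension $m^D-\chi$. Choose $\Gamma$ for this $Z$ by Proposition 6, and lift $F$ to $A[y]$. Then
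$$\dim\bigl(A[y]/(M,\Gamma,F)\bigr)_D=\dim E/(Z+\Gamma)=\max(\chi,0).$$

In degree $D$, the ideal $(M,\Gamma)A[y]$ is a flat limit of ideals $I_t=(w_i-g_{i,t}(x))_i$, obtained by rescaling variables according to the weights. By semicontinuity, for general $t$,
$$\dim\bigl(A[y]/(I_t,F)\bigr)_D\le\max(\chi,0).$$
But $A[y]/I_t$ is a standard polynomial ring in $N$ variables. Generic forms do at least as well as the image of $F$, so $h(n,\mathbf r)\le\max(\chi,0)$. This contradicts (11). ∎

### Proof of Theorem A

Apply Theorem C in each degree $2\le j\le D$, ignoring forms of degree greater than $j$. For large $n$ and every $j\le D$, either the sequence is $j$-regular or $R_j=0$.

So $h_j=\chi_j>0$ as long as $R_j\ne0$. If there is a first $j\le D$ with $R_j=0$, the sequence is $(j-1)$-regular, so $\chi_j\le h_j=0$. This is exactly the truncation in (1). ∎

### Proof of Theorem B

Choose an integer $u$ with $2^du^{1-d}\le\varepsilon$, and partition the variables into $u$ groups of size at most $2n/u$. There are at most $\varepsilon n^d$ monomials of degree $d$ supported in a single group. They generate every monomial of degree $D=u(d-1)+1$. By semicontinuity $R_D=0$, and Theorem A gives assertion 1.

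For assertion 2, append a generic form to the sequence. If it is linear, this replaces $n$ by $n-1$. In each degree $j\le D$, Theorem C says that the longer sequence is $j$-regular or has zero quotient in degree $j$. Multiplication into $R_j$ is accordingly injective or surjective. For $j>D$ the target is zero.

Assertion 3 is a standard consequence of $e$-regularity; see [PR]. Induction on the number of forms shows that the Koszul homology $H_l(f;S)$, for $l\ge1$, lies in degrees at least $e+l$. Hence $\operatorname{Tor}^S_a(H_l,k)$ lies in degrees at least $e+l+a$. In the spectral sequence
$$\operatorname{Tor}^S_a(H_l,k)\Longrightarrow K_{a+l}(f)\otimes_S k,$$
these terms cannot affect homological degree $i$ and internal degree $j$ when $j-i\le e-2$. ∎
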